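# Beyond the Conjecture of Bogomolov-Pop: Arbitrary Fields and Open Homomorphisms

Claude

*Autonomous unpublished manuscript*

## 1. Statement of Results

Birational anabelian geometry studies how much of a field $K$ can be read off from its absolute Galois group $G_K=\operatorname{Aut}(\overline K|K)$. By theorems of Neukirch, Ikeda, Uchida and Pop (see [P1]), infinite finitely generated fields are distinguished from one another by these groups, up to inseparability. Bogomolov [Bo] proposed that in dimension at least two this should persist over an algebraically closed base.

A **function field of dimension $n$** over a field $k$ is a finitely generated extension of transcendence degree $n$. Write $F^i$ for the perfect closure of $F$, and $\operatorname{Isom}^i(F_1,F_2)$ for the isomorphisms $F_1^i\to F_2^i$ modulo powers of Frobenius. Write $\operatorname{Isom}^{\rm Out}$ for continuous isomorphisms modulo conjugation. For absolute Galois groups, the **conjecture of Bogomolov-Pop** says that the natural map
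$$\operatorname{Isom}^i(F_1,F_2)\longrightarrow \operatorname{Isom}^{\rm Out}(G_{F_2},G_{F_1})\tag{1}$$
is bijective when $F_1,F_2$ are function fields of dimension $\ge2$ over algebraically closed fields.

Over $\overline{\mathbb F}_p$ this is due to Bogomolov-Tschinkel [BT1, BT2] and Pop [P2]. Over $\overline{\mathbb Q}$ it is due to Pop [P3] in dimension $\geq 3$ and to Silberstein [Si] for surfaces. Two recent preprints of OpenAI prove it over all algebraically closed fields, from much smaller data: the pro-$\ell$ abelian-by-central quotient [O1], or Milnor K-theory modulo $\ell$ [O2].

All of these results concern isomorphisms, and assume that *both* fields are function fields over algebraically closed fields. We work with the whole Galois group and remove these restrictions. We say that a place $\iota:\overline K\to\overline F\cup\{\infty\}$ **induces** a homomorphism $\varphi:G_F\to G_K$ if
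$$\iota\circ\varphi(\sigma)=\sigma\circ\iota\qquad\text{for all }\sigma\in G_F .$$
All homomorphisms of profinite groups are continuous.

**Theorem 1 (The Birational Anabelian Theorem for Injections).** *Let $F$ be a function field of dimension $\ge2$ over an arbitrary field $k$, and let $K$ be an arbitrary field. Every injective homomorphism $G_F\to G_K$ is induced by a place $\overline K\to\overline F\cup\{\infty\}$, unique up to Frobenius twist.*

**Corollary 2.** *The map (1) is bijective for function fields $F_1,F_2$ of dimension $\ge 2$ over arbitrary fields $k_1,k_2$.*

One can also ask for all fields with a given absolute Galois group. The answer is known for $\mathbb R$ (Artin-Schreier) and for $p$-adic fields (Pop, Efrat, Koenigsmann; see [GKS]). Let $\operatorname{Isom}^h(K,F)$ be the set of pairs consisting of a henselian valuation $v$ of $K$ with trivial inertia group and an element of $\operatorname{Isom}^i(Kv,F)$. Here $Kv$ is the residue field, and $v$ may be trivial. Such a pair gives $G_F\simeq G_{Kv}\simeq G_K$.

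**Theorem 3 (The Galois Characterization of Function Fields).** *Let $F$ be a function field of dimension $\ge2$ over a field $k$.*

1. *If $k$ has finite transcendence degree over its prime field, then $\operatorname{Isom}^h(K,F)\to\operatorname{Isom}^{\rm Out}(G_F,G_K)$ is bijective for every field $K$.*
2. *Otherwise there is a field $K$ with $G_K\simeq G_F$ and $\operatorname{Isom}^h(K,F)=\emptyset$.*

For example, a field has the absolute Galois group of $\overline{\mathbb Q}(x,y)$ exactly when it is henselian with divisible value group and residue field $\overline{\mathbb Q}(x,y)$. The same statement holds for $\mathbb Q(x,y)$.

Our last result treats homomorphisms with a kernel. We say that $\varphi$ **factors through a curve** if it factors through $G_F\to G_{F_0}$ for a relatively algebraically closed subfield $F_0\subset F$ of dimension one over $k$. We write $G_K(\ell)$ for the maximal pro-$\ell$ quotient of $G_K$.

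**Theorem 4 (The Hom-Form).** *Let $F$ and $K$ be function fields of dimension $\geq 2$ over algebraically closed fields $k$ and $\kappa$. Let $\varphi:G_F\to G_K$ be an open homomorphism which does not factor through a curve. Suppose that one of the following holds, where $\ell$ is some odd prime different from both characteristics.*

- *(a) $\kappa$ is uncountable.*
- *(b) For one $x\in K\setminus\kappa$, the Kummer character $G_F\to G_K\to\mathbb Z_\ell$ of $x$ is ramified along only finitely many prime divisors of a normal variety with function field $F$.*
- *(c) No decomposition group of a prime divisor of $F$ has virtually abelian image in $G_K(\ell)$.*

*Then $\varphi$ is induced by a field embedding $\overline K\to\overline F$, unique up to Frobenius twist.*

Curves must be excluded, since their Galois groups are free and map onto $G_K$ whenever $|\kappa|\le|k|$. So Theorem 4 is a complete answer over uncountable fields such as $\mathbb C$. For countable $\kappa$ it falls short of this: condition (b) is necessary as well as sufficient, but we do not know whether it holds automatically.

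The proofs use none of the reconstruction theorems quoted above. The finiteness arguments of [BT2] and [O1] apply Hurwitz estimates to residual curves, and an arbitrary field $K$ has no such curves. We proceed as follows.

1. As in earlier work, commuting elements produce valuations. We use the theorem of Engler-Koenigsmann [EnK] (Section 3).
2. An element $x\in K$ gives points on the tower of Fermat curves studied by Ihara [Ih]. These curves are proper and have good reduction, so the points give *unramified* cohomology classes on covers of a model of $F$. These classes force the divisors attached to $x$ and $1-x$ into a single pencil (Section 4). This is the main new step. A theorem of Esnault-Kerz [EsK] disposes of the Galois action on the Fermat Jacobians.
3. The five pencils on $\mathcal M_{0,5}$ then recover addition (Section 5).

The closest earlier work to the third step is that of Bogomolov-Rovinsky-Tschinkel [BRT], who obtain valuations from homomorphisms of multiplicative groups preserving algebraic dependence. The idea of recovering addition from one-dimensional subfields appears in [BT2] and [CaP]. Hom-forms over arithmetic bases were proved in [Mo] and [CoP].

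## 2. Divisors of Characters, and Pencils

In Sections 2–5, $F$ is a function field of dimension $\ge2$ over an algebraically closed field $k$ of characteristic exponent $p$, and $\ell\ne p$ is an odd prime. We fix trivializations of $\mathbb Z_\ell(1)$. Curves are smooth and projective.

**Definition 5.** A **prime divisor** of $\overline F$ is a valuation $w:\overline F^\times\to\mathbb Q$, trivial on $k$, whose residue field has transcendence degree $\dim F-1$ over $k$. Its inertia and decomposition groups are $T_w\subset D_w\subset G_F$. A **model** is a smooth projective $k$-variety whose function field is a finite extension of $F$ in $\overline F$.

By de Jong [dJ], the function fields of models are cofinal, and any rational map to a projective variety becomes a morphism on some model. Put
$$V=\varinjlim_{F'}H^1(F',\mathbb Q_\ell)=\varinjlim_{F'}\Big(\varprojlim_m F'^\times/F'^{\times\ell^m}\Big)\otimes\mathbb Q,$$
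where $F'\subset\overline F$ runs over the function fields over $k$. The transition maps are injective. Each prime divisor $w$ extends to a linear form on $V$, and $w(a)=0$ means that $a$ is unramified at $w$. In that case $a$ has a restriction $a|_w$ to the residue field.

Let $\operatorname{div}a$ be the function $w\mapsto w(a)$, and put $\mathcal D=\operatorname{div}V$. The group $\operatorname{Aut}(\overline F|k)$ acts on $V$ and on $\mathcal D$.

If $X$ is a model and $a\in H^1(k(X),\mathbb Q_\ell)$, put $a_X=\sum_D\operatorname{ord}_D(a)D$. This sum may be infinite, but its coefficients tend to zero. Up to a scalar it is an $\ell$-adic limit of principal divisors, so it is numerically trivial. By purity,
$$a_X=0\iff a\in H^1(X,\mathbb Q_\ell)\iff\operatorname{div}a=0.$$

**Definition 6.** A **pencil** is an algebraically closed subfield $E\subset\overline F$ of transcendence degree one over $k$. We let $V_E\subset V$ consist of the classes coming from curves $C$ with $k(C)\subset E$, and put $\mathcal D_E=\operatorname{div}V_E$. A prime divisor is **$E$-horizontal** if it is trivial on $E$, and **$E$-vertical** otherwise.

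Since Jacobians are divisible, $\mathcal D_E$ consists of the pullbacks from such curves of all $\mathbb Q_\ell$-divisors of degree zero with coefficients tending to zero. If $w$ is $E$-horizontal, then $a\mapsto a|_w$ is injective on $V_E$.

If $E$ is not algebraic over a subfield $A\supset k$ of $\overline F$, then each point of a curve in $E$ extends to a prime divisor of $\overline F$ which is trivial on $A$. In particular,
$$\mathcal D_E\cap\mathcal D_{E'}=0\qquad\text{if }E\ne E'.\tag{2}$$

**Lemma 7 (Vertical Divisors).** *Let $f:X\to C$ be a morphism from a model onto a curve with $k(C)\subset E$, and let $a\in H^1(k(X),\mathbb Q_\ell)$. If no component of $a_X$ dominates $C$, then $a\in V_E+H^1(X,\mathbb Q_\ell)$.*

*Proof.* We may assume that $f$ has connected fibers. Apply Zariski's lemma to each fiber, on a general complete intersection surface. It shows that the numerically trivial divisor $a_X$ is the pullback of a divisor on $C$, necessarily of degree zero. Subtract a class on $C$ with this divisor. ∎

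The next argument combines the Albanese map with the Hodge index theorem, as in Totaro [To] and Bogomolov-Pirutka-Silberstein [BPS].

**Lemma 8 (Contracted Divisors).** *Let $U$ be open in a model $X$, and let $0\ne\theta\in H^1(U,\overline{\mathbb Q}_\ell)$. Let $S$ be a set of prime divisors of $U$ at whose generic points $\theta$ vanishes.*

1. *If $S$ is infinite, then $\theta\in V_E\otimes\overline{\mathbb Q}_\ell$ for some pencil $E$.*
2. *If $U=X$ and $S$ supports a nonzero numerically trivial $\mathbb Q$-divisor $Z$, then there is a morphism from $X$ onto a curve which maps each member of $S$ to a point.*

*Proof.* Let $U\to A$ be Serre's semi-abelian Albanese map. It induces an isomorphism on $H^1(-,\overline{\mathbb Q}_\ell)$. Let $B\subset A$ be the connected subgroup generated by differences of points on the same member of $S$. It is dominated by a product of smooth loci of members of $S$, through a signed sum map, and $\theta$ pulls back to zero on this product. Hence $\theta|_B=0$, and $\theta$ comes from $A/B$. So $g:U\to A/B$ is nonconstant and maps each member of $S$ to a point. It remains to exclude $\dim g(U)\ge2$.

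If $\dim g(U)\geq 2$, then only finitely many divisors are mapped to points, which settles case 1. In case 2, write $Z=Z_+-Z_-$ with $Z_\pm$ effective and without common component, and restrict to a general complete intersection surface. There the pullback of an ample class under $g$ has positive square and is orthogonal to $Z_+\neq0$. So $Z_+^2<0$. But $Z_+^2=Z_+\cdot Z_-\ge0$, a contradiction. ∎

Let $\pi$ be the maximal torsion-free abelian pro-$\ell$ quotient of $\pi_1(X)$, where $X$ is a model. A subset of $\operatorname{Hom}(\pi,\overline{\mathbb Q}_\ell^\times)$ is **quasi-linear** if it is a finite union of torsion translates of subgroups $\operatorname{Hom}(\pi/\pi',\overline{\mathbb Q}_\ell^\times)$ with $\pi/\pi'$ torsion-free. Such sets are stable under finite intersections.

**Theorem 9 (Esnault-Kerz [EsK, Theorem 1.3 and Lemma 3.1]).** *Let $\mathcal F\in D^b_c(X,\overline{\mathbb Q}_\ell)$ be defined over a finitely generated field. Then each set $\{\psi\mid\dim H^i(X,\mathcal F\otimes\psi)>j\}$ is quasi-linear. Torsion characters are Zariski dense in every quasi-linear set.*

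**Corollary 10 (Untwisting).** *Let $\chi$ be a character of $\pi$, and suppose that $0\ne\xi\in H^1(X,\chi)$ vanishes at the generic points of a finite set $S$ of prime divisors. Then some connected finite étale cover $X'\to X$ carries a class $0\neq\theta\in H^1(X',\overline{\mathbb Q}_\ell)$ which vanishes at the generic points of all divisors above $S$.*

*Proof.* Let $\nu:\tilde S\to X$ be the disjoint union of the normalizations of the members of $S$, and let
$$N(\psi)=\ker\big(H^1(X,\psi)\to H^1(\tilde S,\psi)\big).$$
Since $\tilde S$ is normal, $\xi\in N(\chi)$. Let $\mathcal K$ be the complex $[\overline{\mathbb Q}_\ell\to\nu_*\overline{\mathbb Q}_\ell]$ in degrees $0,1$. The long exact sequence gives
$$\dim N(\psi)=h^1(\mathcal K\otimes\psi)-h^0(\nu_*\overline{\mathbb Q}_\ell\otimes\psi)+h^0(\psi)-h^0(\mathcal K\otimes\psi).$$
So $\{\psi\mid N(\psi)\ne0\}$ is a nonempty Boolean combination of quasi-linear sets. It therefore contains a torsion character. Take the cover which trivializes that character. ∎

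## 3. The Local Theory: Inertia and Valuations

Let $K$ be a field containing a primitive $\ell$-th root of unity, and let $K(\ell)$ be its maximal Galois pro-$\ell$ extension. A valuation of $K$ is **$\ell$-henselian** if it extends uniquely to $K(\ell)$. In residue characteristic $\ne\ell$ this is equivalent to $1+\mathfrak m_v\subset K^{\times\ell}$. In that case the inertia group in $G_K(\ell)$ is abelian and torsion-free, conjugation acts on it by the cyclotomic character, and the quotient is $G_{Kv}(\ell)$. See [EP] for these facts.

**Theorem 11 (Engler-Koenigsmann [EnK]).** *If $G_K(\ell)$ is not procyclic and has a nontrivial abelian closed normal subgroup, then $K$ has a nontrivial $\ell$-henselian valuation of residue characteristic $\ne\ell$.*

Fix a homomorphism $\varphi:G_F\to G_K$, and let $\rho:G_F\to G_K(\ell)$ be the induced map.

**Definition 12.** A prime divisor $w$ is **valuative** if $K(\ell)$ has a valuation $v$ of residue characteristic $\neq\ell$ whose inertia and decomposition groups satisfy $\rho(T_w)\subset T_v$ and $\rho(D_w)\subset D_v$.

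**Proposition 13.** *If $\rho(D_w)$ is nonabelian, then $w$ is valuative.*

*Proof.* Write $H=\rho(D_w)=G_M(\ell)$, where $M\subset K(\ell)$ is the fixed field. Wild inertia dies in $H$, and $k$ contains all roots of unity. Hence $\rho(T_w)$ is central in $H$.

By Zorn's lemma there is a minimal valuation ring $\mathcal O_v$ of $M$ with $1/\ell\in\mathcal O_v$ and $1+\mathfrak m_v\subset M^{\times\ell}$. Extend $v$ to $K(\ell)$, and let $T$ be its inertia group in $H$. It suffices to show that $T$ contains the center of $H$.

Suppose that a central element $\tau$ lies outside $T$. By minimality, $Mv$ has no nontrivial $\ell$-henselian valuation of residue characteristic $\neq\ell$. So $H/T$ is procyclic by Theorem 11, and $\tau$ generates an open subgroup of it. Since $H$ is nonabelian, $T\ne1$. Hence the cyclotomic character $H/T\to1+\ell\mathbb Z_\ell$ kills $\tau$, and is therefore trivial. Thus $T$ is central with procyclic quotient, and $H$ is abelian. This is a contradiction. ∎

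## 4. The Global Theory I: Fermat Curves and the Pencil Theorem

Assume now that $\mu_{\ell^\infty}\subset K$. An element $x\in\overline K^\times$ has a Kummer character $G_{K(x)}\to\mathbb Z_\ell$, which pulls back to a class $\varphi^*x\in V$. We obtain a homomorphism
$$d:\overline K^\times\to\mathcal D,\qquad d(x)=\operatorname{div}\varphi^*x,\qquad\text{with}\quad d(\varphi(\sigma)x)=\sigma\, d(x).\tag{3}$$

**Definition 14.** An element $x\ne0,1$ is **nondegenerate** if $d(x)$ and $d(1-x)$ are linearly independent over $\mathbb Q_\ell$. If moreover both lie in $\mathcal D_E$, we call $E$ the **pencil of $x$**. It is unique by (2).

**Theorem 15 (The Pencil Theorem).** *Suppose that one of the following holds.*

- *(A) Every prime divisor is valuative.*
- *(B) $K$ contains an algebraically closed field, and for some pencil $E_0$ every $E_0$-horizontal prime divisor is valuative.*

*Then every nondegenerate $x\in K$ has a pencil.*

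*Proof.* The characters $a=\varphi^*x$ and $b=\varphi^*(1-x)$ of $G_F$ are independent. Choose $\sigma_1,\sigma_2\in G_F$ with
$$\delta=a(\sigma_1)b(\sigma_2)-a(\sigma_2)b(\sigma_1)\ne0,$$
and let $n$ be a power of $\ell$ which does not divide $\delta$.

**Step 1: A nonzero class.** Let $\Phi$ be the projective Fermat curve $u^n+z^n=1$, with Jacobian $J$. Its **cusps** are the points where $u^n\in\{0,1,\infty\}$. Put
$$P_0=(0,1),\qquad P=(x^{1/n},(1-x)^{1/n}),\qquad K_n=K(P).$$
Let $\Delta$ be the geometric pro-$\ell$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$, which is free. We use three classical facts (compare [Ih]).

- $\Phi$ is smooth over $\mathbb Z[1/\ell]$. For each cusp $Q$ the divisor $nQ$ is a line section, so differences of cusps are torsion.
- The nonzero eigenspaces of $\mu_n^2$ on $T_\ell J\otimes\overline{\mathbb Q}_\ell$ are lines. So $G_K$ acts by a sum of characters.
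- $G_{K_n}$ acts on $T_\ell J$ through a pro-$\ell$ group. Indeed, $T_\ell J$ is a subquotient of $\Delta$, and the action on $\Delta^{\rm ab}$ is trivial.

Thus the $\ell$-power division points of $P-P_0$ are defined over $K(\ell)$. A compatible system of them gives a cocycle
$$c:\operatorname{Gal}(K(\ell)|K_n)\to T_\ell J.$$
The commutator $\tau=\rho([\sigma_1,\sigma_2])$ fixes $K_n$ and acts trivially on $T_\ell J$. We claim that $c(\tau)\ne0$.

We use the standard Heisenberg cover. Let $\zeta$ be a primitive $n$-th root of unity, and put
$$h(u)=\prod_{i=1}^{n-1}(1-\zeta^iu)^i,\qquad\text{so that}\qquad h(\zeta u)=h(u)\Big(\frac{1-u}{z}\Big)^n.$$
Evaluate at $P$. A $K$-automorphism which multiplies $u$ by $\zeta^r$ multiplies $h^{1/n}$ by an $n$-th root of unity times $z^{-r}\prod_{0\le j<r}(1-\zeta^ju)$. Composing $\rho(\sigma_1)$ and $\rho(\sigma_2)$ in both orders, we find that $\tau$ multiplies $h(P)^{1/n}$ by the $\delta$-th power of a primitive $n$-th root of unity. So $\tau$ moves $h(P)^{1/n}$.

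On the other hand, $h(P_0)=1$, and the divisor of $h$ on $\Phi$ is divisible by $n$ because $n$ is odd. So $h^{1/n}$ defines an étale cover split over $P_0$, which comes from the isogeny $n:J\to J$. Hence $h(P)^{1/n}$ lies in the field generated over $K_n$ by the $n$-division points of $P-P_0$. This proves the claim.

Coboundaries vanish on $\tau$. Pull $c$ back by $\rho$ and project to a suitable eigenspace. We obtain a character $\chi$ of an open subgroup of $G_F$ and a nonzero class $\xi$ in $H^1$ with coefficients in $\chi$. It stays nonzero on smaller open subgroups.

Choose a model $X$ such that $G_{k(X)}$ lies in this subgroup and has torsion-free image under $\chi$. Let $S$ be the set of components of $a_X$ and $b_X$.

**Step 2: Local behavior.** Let $D$ be a prime divisor of $X$ lying below a valuative $w$, and let $v$ be as in Definition 12. The curve $\Phi$ is proper and has good reduction at $v$. So the $\ell$-power division points of $P-P_0$ are unramified at $v$. Hence $\chi$ and $\xi$ are unramified along $D$.

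Suppose also that $D\in S$. Then $x$ or $1-x$ is not a $v$-unit, so $P$ has the same reduction as some cusp $Q$. The point $P-Q$ has a unique compatible system of $\ell$-power division points reducing to zero, and the decomposition group over $K_n$ fixes this system. Since $Q-P_0$ is torsion, $\xi$ vanishes at the generic point of $D$.

**Step 3: The class is global.** Under (A), Step 2 and purity give:

$(\ast)$ *$\chi$ is unramified on $X$, the class $\xi$ lies in $H^1(X,\chi)$, and $\xi$ vanishes at the generic point of each $D\in S$.*

Under (B) the action on $T_\ell J$ is trivial. So we take $\chi=1$ and $\xi\in H^1(k(X),\mathbb Q_\ell)$. We may assume that $X$ maps onto a curve in $E_0$. If every member of $S$ is $E_0$-vertical, Lemma 7 finishes the proof. Otherwise let $D_0\in S$ be horizontal. We show that $(\ast)$ holds again.

By Step 2 and Lemma 7, $\xi=\xi'+\theta$ with $\xi'\in V_{E_0}$ and $\theta\in H^1(X,\mathbb Q_\ell)$. Then $\xi'|_{D_0}=-\theta|_{D_0}$ is everywhere unramified. Since $D_0$ dominates the curve, $\operatorname{div}\xi'=0$. Hence $\xi\in H^1(X,\mathbb Q_\ell)$.

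The point $x$ defines a homomorphism $G_{k(X)}\to\Delta$, and $a$, $b$ and $\xi$ factor through its image. For $D\in S$, the image of the inertia group is nontrivial and central in the image of the decomposition group. As $\Delta$ is free, the latter image is procyclic and the former is open in it. Since $\xi$ kills inertia, it kills the decomposition group. This proves $(\ast)$.

**Step 4: The pencil.** Some nonzero numerically trivial $\mathbb Q$-divisor $Z$ is supported on finitely many members of $S$. If $S$ is infinite, this holds because the Picard number is finite. If $S$ is finite, then $a_X\ne0$ is a numerical relation over $\mathbb Q_\ell$, so there is also one over $\mathbb Q$.

Let $S_1\subset S$ be finite and contain the support of $Z$. By $(\ast)$, Corollary 10 and Lemma 8, there are a finite étale cover $X'\to X$ and a morphism from $X'$ onto a curve which contracts all divisors above $S_1$. Let $E$ be the pencil of this curve. By Zariski's lemma, as in Lemma 7, the function $w\mapsto w(Z)$ is a nonzero element of $\mathcal D_E$. By (2), $E$ does not depend on $S_1$.

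Hence every prime divisor above $S$ is $E$-vertical. Lemma 7, applied on $X'$, gives $\operatorname{div}a,\operatorname{div}b\in\mathcal D_E$. ∎

## 5. The Global Theory II: From Pencils to Places

In this section $\Omega$ is any field and $d:\Omega^\times\to\mathcal D$ is any homomorphism. We keep the terminology of Definition 14, and assume that every nondegenerate element has a pencil.

**Theorem 16 (The Reconstruction Theorem).** *Suppose that at least two pencils occur. Then there are a place $\iota:\Omega\to\overline F\cup\{\infty\}$ and $\epsilon\in\mathbb Q_\ell^\times$ such that*
$$d(z)=\epsilon\operatorname{div}\iota(z)\qquad\text{whenever }\iota(z)\ne0,\infty.\tag{4}$$
*The only other such pairs are $(\iota^q,\epsilon/q)$ with $q\in p^{\mathbb Z}$. The place $\iota$ takes finite values outside $k$.*

We need three lemmas. A **ruling** of a product of two curves is a fiber of one of the projections.

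**Lemma 17 (Three Pencils).** *Let $E_1,E_2,E_3$ be distinct pencils. Let $\alpha\in\mathcal D_{E_1}$ and $\beta\in\mathcal D_{E_2}$ come from curves $C_1$ and $C_2$, and suppose that $0\ne\alpha-\beta\in\mathcal D_{E_3}$. Then there are nonconstant $f\in k(C_1)$, $g\in k(C_2)$ and $e\in\mathbb Q_\ell^\times$ with*
$$E_3\cap k(C_1\times C_2)=k(f/g),\qquad\alpha=e\operatorname{div}f,\qquad\beta=e\operatorname{div}g.$$
*Moreover $\alpha-\beta$ spans $\mathcal D_{E_3}\cap(\mathcal D_{E_1}+\mathcal D_{E_2})$.*

*Proof.* By (2), $\alpha$ and $\beta$ are nonzero. Put $W=C_1\times C_2$. The pencil $E_3$ is algebraic over $k(W)$, since otherwise $\alpha-\beta$ would be nonzero at a prime divisor trivial on $k(W)$. The group $\operatorname{Aut}(\overline F|k(W))$ fixes $\alpha-\beta$, so it stabilizes $E_3$ by (2). Hence $E_3\cap k(W)$ is the function field of a curve $C_3$, and $\alpha-\beta$ is pulled back from $C_3$. Let $\Sigma\subset C_3$ be its support, which has at least two points.

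The fibers of $W\dashrightarrow C_3$ over $\Sigma$ consist of rulings, and rulings of both kinds occur. A map from $W$ to an abelian variety which contracts a ruling of each kind is constant. Hence $C_3\simeq\mathbb P^1$.

Choose a coordinate on $C_3$ with $0,\infty\in\Sigma$. Its divisor on $W$ consists of rulings, so it has the form $f/g$. Both $f$ and $g$ are nonconstant because $E_3\ne E_1,E_2$. For $c\in k^\times$ the curve $f=cg$ is not a union of rulings, so $\Sigma=\{0,\infty\}$. Thus $\alpha-\beta=e\operatorname{div}(f/g)$, and (2) gives the formulas for $\alpha$ and $\beta$.

After enlarging $C_1$ and $C_2$, the same argument shows that any second element of the intersection is also supported over $\{0,\infty\}$. ∎

We call $s\in\overline F\setminus k$ an **$\epsilon$-coordinate** of $x$ if $d(x)=\epsilon\operatorname{div}s$ and $d(1-x)=\epsilon\operatorname{div}(1-s)$. In that case $s^q$ is an $\epsilon/q$-coordinate for each $q\in p^{\mathbb Z}$.

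**Lemma 18.** *If a nondegenerate $x$ has an $\epsilon$-coordinate $s$ and an $\epsilon'$-coordinate $s'$, then $q=\epsilon/\epsilon'$ lies in $p^{\mathbb Z}$ and $s'=s^q$.*

*Proof.* The number $q$ is rational. It is positive, since otherwise $s'$ and $1-s'$ would both vanish at a pole of $s$. After a Frobenius twist, $q=i/j$ with $i,j$ positive, coprime, and prime to $p$. Write $s=r^j$. Then $s'=cr^i$ and $(1-cr^i)^j=c'(1-r^j)^i$ for constants $c,c'$. Comparing multiplicities of roots gives $i=j=1$, and then $c=1$. ∎

**Lemma 19 (Five Pencils).** *Let $x,y$ be nondegenerate with distinct pencils $E_1,E_2$. Then for some $\epsilon$ they have $\epsilon$-coordinates $s,t$ such that $d(x-y)=\epsilon\operatorname{div}(s-t)$.*

*Proof.* Put
$$\alpha=d(x),\quad\alpha'=d(1-x),\quad\beta=d(y),\quad\beta'=d(1-y),\quad\gamma=d(x-y).$$
The first four are linearly independent. Consider the pairs
$$(z,z')=(x,y),\qquad(1-x,1-y),\qquad(x(1-y),y(1-x)).$$
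In each case $z-z'=\pm(x-y)$. If $z'/z$ is degenerate, then $\gamma$ lies on the affine line through $d(z)$ and $d(z')$, hence in $\mathcal D_{E_1}+\mathcal D_{E_2}$. If $z'/z$ is nondegenerate, then its pencil differs from $E_1$ and $E_2$, and the last assertion of Lemma 17 gives $\gamma\notin\mathcal D_{E_1}+\mathcal D_{E_2}$.

The line through $\alpha,\beta$ does not meet the line through $\alpha',\beta'$. It follows that $\gamma\notin\mathcal D_{E_1}+\mathcal D_{E_2}$ and that all three quotients are nondegenerate. Call their pencils $E_3,E_4,E_5$. We have $E_3\ne E_4$, since otherwise $\alpha-\alpha'=(\gamma-\alpha')-(\gamma-\alpha)$ would lie in $\mathcal D_{E_3}$.

Choose a curve $C_1$ carrying $\alpha,\alpha'$ and a curve $C_2$ carrying $\beta,\beta'$, and put $W=C_1\times C_2$. Lemma 17 gives functions $f/g$, $f'/g'$, $f''/g''$ for $E_3,E_4,E_5$. The divisors of $f,f',f''$ are proportional to $\alpha,\alpha',\alpha-\alpha'$ respectively.

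For $\sigma\in\operatorname{Aut}(\overline F|k(W))$ we have $\sigma\gamma-\gamma\in\mathcal D_{E_3}\cap\mathcal D_{E_4}=0$. So $\gamma-\alpha$ is the pullback under $f/g$ of a divisor on $\mathbb P^1$. Let $A$ be the part of that divisor on $\mathbb G_m$. It is nonzero because $\gamma\notin\mathcal D_{E_1}+\mathcal D_{E_2}$. Its coefficients tend to zero, so its stabilizer in $k^\times$ is a finite group $\mu_m$.

Let $\gamma^\circ=(f/g)^*A$. This is the divisor of $\gamma$ on $W$ with the rulings removed. For all but finitely many $Q\in C_1$, its restriction to $\{Q\}\times C_2$ is $g^*(f(Q)\cdot A^{-1})$. Two such points therefore give the same restriction exactly when they have the same image under $f^m$.

The same divisor $\gamma^\circ$ arises from $E_4$ and from $E_5$. So $f^m$ and the corresponding powers of $f'$ and $f''$ have the same general fibers. They therefore generate the same perfect field, which is that of a projective line. On this line each of $\alpha,\alpha',\alpha-\alpha'$ is supported at exactly two points. Since $\alpha$ and $\alpha'$ are independent, their supports share exactly one point, and their coefficients there agree. Hence $x$ has an $\epsilon$-coordinate $s$, and $f^m\in k^\times s^r$ with $r\in\pm p^{\mathbb Z}$. In the notation of Lemma 17, $\epsilon=er/m$.

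The same reasoning applies to $y$, with the same $e$ and $m$. After a Frobenius twist, $y$ has a $\pm\epsilon$-coordinate $t$. Since $A$ is $\mu_m$-invariant, $\gamma-\alpha$ is pulled back under $s/t^{\pm1}$. Likewise $\gamma-\alpha'$ is pulled back under $(1-s)/(1-t)^{\pm1}$, with the same sign.

Both of these functions are constant on each component of $\gamma^\circ$, while $s$ and $t$ are not. This is impossible for the minus sign. For the plus sign it forces both constants to equal $1$. Therefore
$$\gamma-\alpha\in\Big\langle\operatorname{div}\frac ts,\ \operatorname{div}\frac{s-t}s\Big\rangle,\qquad
\gamma-\alpha'\in\Big\langle\operatorname{div}\frac{1-t}{1-s},\ \operatorname{div}\frac{s-t}{1-s}\Big\rangle.$$
The divisors of $s,t,1-s,1-t,s-t$ are independent. Comparing coefficients gives $\gamma=\epsilon\operatorname{div}(s-t)$. ∎

*Proof of Theorem 16.* By Lemmas 18 and 19, we can fix $\epsilon$ so that every nondegenerate $x$ has a unique $\epsilon$-coordinate $\iota(x)$. Let $\Gamma\subset\Omega\times\overline F$ be the graph of $\iota$. We extend $\iota$ in the manner of Weil's group chunk argument.

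**Step 1: A ring.** Call two elements of $\Gamma$ independent if their second coordinates are algebraically independent over $k$. The set $\Gamma$ is stable under $g\mapsto1-g$ and $g\mapsto1/g$. If $g,h$ are independent, Lemma 19 gives $g/h\in\Gamma$. Then, in turn,
$$gh,\qquad g-h=g(1-h/g),\qquad-h=(g-h)-g,\qquad g+h$$
lie in $\Gamma$. In particular at least three pencils occur.

The set $R=\Gamma+\Gamma$ contains $\Gamma$ and $1$, and is stable under negation. Let $g_1,g_2,g_3\in\Gamma$ with $g_1,g_2$ dependent, and choose $h\in\Gamma$ independent of each of them. Then $g_4=(g_1+h)+g_2$ lies in $\Gamma$, and
$$g_1+g_2+g_3=g_4+(g_3-h),\qquad g_1g_2=g_1(g_2-h)+g_1h,\qquad g_1+g_2=g_4-h.$$
Together with the independent case, the first two identities show that $R$ is a ring. The third shows that *an element of $R$ with nonconstant second coordinate lies in $\Gamma$*, since $g_4$ and $h$ are then independent.

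If $(0,c)\in R$, adding a suitable element of $\Gamma$ shows that $c=0$. So $R$ is the graph of a ring homomorphism $\iota:\mathcal O\to\overline F$ on a subring $\mathcal O\subset\Omega$. If $\iota(z)\ne0$, choose a nondegenerate $x$ with $\iota(zx)\notin k$. Then $zx$ is nondegenerate. Hence $z\in\mathcal O^\times$ and (4) holds for $z$.

**Step 2: A valuation ring.** Let $z\in\Omega\setminus\mathcal O$. Choose nondegenerate $x,y$ with different pencils, and put
$$(x_1,x_2,x_3,x_4)=\Big(0,\ x,\ \frac x{1-x},\ y\Big),\qquad P_i=d(z-x_i),\qquad Q_{ij}=d(x_i-x_j).$$
The six points $Q_{ij}$ are affinely independent. Indeed, by (4) the three involving $y$ are linearly independent modulo $\langle d(x),d(1-x)\rangle$. The other three are $d(x)$, $d(x)-d(1-x)$ and $2d(x)-d(1-x)$.

The element $(z-x_i)/(x_j-x_i)$ lies outside $\mathcal O$, so it is degenerate. Hence $Q_{ij}$ lies on the line through $P_i$ and $P_j$ whenever $P_i\ne P_j$. If there are $r$ distinct points among the $P_i$, their affine span contains at most $r$ of the $Q_{ij}$. But for $r=2,3,4$ there are at least $3,5,6$ pairs with $P_i\ne P_j$. So $r=1$.

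Now put $u=1/x-1/z$, so that $1-u=1/z-1/x_3$. From $P_1=P_2=P_3$ we get $d(u)=-d(x)$ and $d(1-u)=-d(x_3)$. So $u$ is nondegenerate, and $1/z=1/x-u\in\mathcal O$. Thus $\mathcal O$ is a valuation ring with maximal ideal $\ker\iota$, and $\iota$ is a place.

**Step 3: Uniqueness.** Let $(\iota',\epsilon')$ also satisfy (4). If $\iota'(x)\in\{0,1,\infty\}$, then $\iota'$ sends one of $1-x$, $x$, $1-1/x$ to $1$, so $x$ is degenerate. Hence for nondegenerate $x$, the value $\iota'(x)$ is an $\epsilon'$-coordinate. Lemma 18 gives $\iota'(x)=\iota(x)^q$ with $q=\epsilon/\epsilon'\in p^{\mathbb Z}$. So $\iota'=\iota^q$ on $\mathcal O$, and therefore everywhere. ∎

**Corollary 20.** *Let $\varphi$ and $d$ be as in Section 4. Suppose that every nondegenerate element of $\overline K$ has a pencil, and that two pencils occur. Then the place $\iota$ of Theorem 16 induces $\varphi$, and every place inducing $\varphi$ is a Frobenius twist of $\iota$.*

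*Proof.* By (3), the place $\sigma^{-1}\circ\iota\circ\varphi(\sigma)$ satisfies (4) with the same $\epsilon$, so it equals $\iota$.

Conversely, let $\iota'$ induce $\varphi$. It is bijective on $\mu_{\ell^\infty}$, and it maps the roots of a unit $z$ equivariantly to the roots of $\iota'(z)$. So $\varphi^*z$ is a fixed $\mathbb Z_\ell^\times$-multiple of the Kummer class of $\iota'(z)$. Thus $\iota'$ satisfies (4) for some scalar, and uniqueness applies. ∎

## 6. The Proof of the Birational Anabelian Theorem for Injections

*Proof of Theorem 1.* Let $\varphi:G_F\to G_K$ be injective, and choose an odd prime $\ell$ different from both characteristics. We first assume that $k$ is algebraically closed, that $\mu_\ell\subset K$, and that $\varphi$ is bijective.

Then $\rho$ is the maximal pro-$\ell$ quotient of $G_F$. For every prime divisor $w$, the group $\rho(D_w)$ maps onto $G_{Fw}(\ell)$. This is nonabelian, because $Fw$ is a function field of positive dimension. By Proposition 13, every $w$ is valuative.

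The group $\rho(T_w)$ is nontrivial, lies in $T_v$, and is central in $\rho(D_w)$. So the cyclotomic character of $K$ is trivial on $\varphi(D_w)$. The groups $D_w$ generate $G_F$ topologically, by Hilbert irreducibility. Hence $\mu_{\ell^\infty}\subset K$.

The same reasoning applies to each finite extension of $K$ and the corresponding extension of $F$. By Theorem 15(A), every nondegenerate element of $\overline K$ has a pencil.

We next show that two pencils occur. Let $w_1,w_2$ be distinct normalized prime divisors of $F$, and choose $f\in F$ with $w_1(f)=w_2(1-f)=1$. The isomorphism $\varphi^*:K^\times/\ell\to F^\times/\ell$ respects cup products. By the Merkurjev-Suslin theorem [MS], the kernel of the cup product on $(K^\times/\ell)^{\otimes2}$ is generated by the tensors $x\otimes(1-x)$. So, modulo $\ell$, the tensor $f\otimes(1-f)$ is a sum of tensors $\varphi^*x\otimes\varphi^*(1-x)$.

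The alternating form $w_1\wedge w_2$ is nonzero on $f\otimes(1-f)$, hence on one of the summands. The corresponding $x$ is nondegenerate, and every extension of $w_1$ is vertical for its pencil. Repeat this with $w_1$ the restriction of a prime divisor horizontal for that pencil. We obtain a second pencil, and Corollary 20 proves the theorem in this case.

In general, put $N=G_{F\overline k}\cap\varphi^{-1}(G_{K(\mu_\ell)})$. This is a normal subgroup of $G_F$, and it is the Galois group of a function field over $\overline k$. Apply the first case to $N$ and the fixed field of $\varphi(N)$. We find that $\varphi|_N$ is induced by a place $\iota$, unique up to Frobenius twist.

For $\sigma\in G_F$, the place $\sigma^{-1}\circ\iota\circ\varphi(\sigma)$ also induces $\varphi|_N$. So it equals $\iota^q$ for some $q\in p^{\mathbb Z}$. Choose $x$ with $\iota(x)\in\overline F\setminus\overline k$. Choose $m\geq1$ such that $\varphi(\sigma)^m$ fixes $x$ and $\sigma^m$ fixes $\iota(x)$. Then $\iota(x)=\iota(x)^{q^m}$, so $q=1$. Thus $\iota$ induces $\varphi$. ∎

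We recall three facts from [FJ]. Function fields of positive dimension are Hilbertian. A Hilbertian field has no nontrivial henselian valuation. Its absolute Galois group has no nontrivial prosolvable closed normal subgroup.

*Proof of Corollary 2.* Let $\varphi:G_{F_2}\to G_{F_1}$ be an isomorphism, and let $\iota$ and $\iota'$ induce $\varphi$ and $\varphi^{-1}$. Their valuation rings are Galois-stable, so they define henselian valuations on $F_1$ and $F_2$. These are trivial, so $\iota$ and $\iota'$ are field embeddings.

The composite $\iota\circ\iota'$ induces the identity, so it is a power of Frobenius. Hence $\iota$ is bijective, and it restricts to an isomorphism $F_1^i\to F_2^i$. The injectivity of (1) follows from the uniqueness in Theorem 1. ∎

## 7. Application: The Fields with the Galois Group of a Function Field

Let $k_0\subset\overline k$ be the algebraic closure of the prime field.

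*Proof of Theorem 3, part 1.* Injectivity follows from the uniqueness in Theorem 1. Let $\varphi:G_F\to G_K$ be an isomorphism, induced by $\iota$. As above, $\iota$ defines a henselian valuation $v$ on $K$. The finite values of $\iota$ form an algebraically closed $G_F$-stable subfield $\Omega\subset\overline F$.

Under $\varphi$, the inertia group of $v$ corresponds to the kernel of the action of $G_F$ on $\Omega$. This kernel is therefore prosolvable and normal, hence trivial.

Suppose that $\Omega\ne\overline F$. Since $\overline F$ has finite transcendence degree, there is a normal quasi-projective $k_0$-variety $W$ with $\overline{k_0(W)}=\overline F$. We may choose it with dominant morphisms to two varieties whose function fields have algebraic closures $\overline k$ and $\Omega$. Both morphisms have fibers of positive dimension. So a general hyperplane section of $W$ is irreducible and dominates both targets.

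This section gives a prime divisor $w$ of $\overline F$ over $\overline k$ which is trivial on $\Omega$. For $\sigma\in T_w\subset G_{F\overline k}$ and $z\in\Omega$ we have $\sigma z-z\in\Omega\cap\mathfrak m_w=0$. Since $T_w\ne1$, this contradicts the triviality of the kernel.

Hence $\iota$ gives an equivariant isomorphism $\overline{Kv}\simeq\overline F$. Taking invariants gives $(Kv)^i\simeq F^i$. ∎

*Proof of Theorem 3, part 2.* Let $\lambda$ be the transcendence degree of $k$, which is now infinite. List the finite Galois extensions of $F$ as $(F_\alpha)_{\alpha<\lambda}$. We construct an increasing chain of algebraically closed $G_F$-stable subfields $\Omega_\alpha\subset\overline F$, of transcendence degree less than $\lambda$, such that
$$\Omega_\alpha\cap\overline k=k_0,\qquad F_\alpha\subset F\Omega_{\alpha+1}.$$
Start with $\Omega_0=k_0$, and take unions at limit ordinals.

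Fix a transcendence basis $y=(y_1,\dots,y_n)$ of $F|k$. Given $\Omega_\alpha$, choose a basis $(e_i)$ of $F_\alpha|F$. Choose an algebraically closed $k_1\subset\overline k$ of transcendence degree less than $\lambda$ such that $B=\overline{k_1(y)}$ contains $\Omega_\alpha$ and all conjugates of the $e_i$. Take elements $s_i,t_i\in k$ algebraically independent over $k_1$, and put
$$z_i=s_i+t_iy_1,\qquad\theta=\sum_i z_ie_i.$$
Let $\Omega_{\alpha+1}$ be the algebraic closure of the field generated over $\Omega_\alpha$ by the conjugates of $\theta$.

These conjugates are obtained from the $z_i$ by an invertible matrix over $B$, so they are algebraically independent over $B$. Hence $F(\theta)=F_\alpha$ and $\Omega_{\alpha+1}\cap B=\Omega_\alpha$.

Let $c\in\Omega_{\alpha+1}\cap\overline k$. Then $c$ is algebraic over $k_1(y,z)$. It is therefore also algebraic over $k_1(y',z')$, where $y'$ is a new set of indeterminates and $z_i'=s_i+t_iy_1'$. But $y,z,y',z'$ are algebraically independent over $k_1$. So $c\in k_1\subset B$, and thus $c\in\Omega_\alpha\cap\overline k=k_0$. This completes the construction.

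Put $\Omega=\bigcup_\alpha\Omega_\alpha$ and $K=\Omega\cap F^i$. Then $\overline K=\Omega$, and restriction $G_F\to G_K$ is an isomorphism. It is induced by the inclusion $\Omega\subsetneq\overline F$.

If $\operatorname{Isom}^h(K,F)$ were nonempty, some isomorphism $G_F\to G_K$ would be induced by a surjective place. By Corollary 2, applied to automorphisms of $G_F$, every isomorphism would then be induced by a surjective place. This contradicts the uniqueness in Theorem 1. ∎

## 8. Application: Open Homomorphisms

*Proof of Theorem 4.* Let $K'|K$ be finite. Since $\varphi$ is open, $\varphi^*$ is injective on $(K'^\times/\kappa^\times)\otimes\mathbb Q_\ell$. The first cohomology of a model is finite-dimensional. Hence
$$d\text{ has finite-dimensional kernel on }(K'^\times/\kappa^\times)\otimes\mathbb Q_\ell.\tag{5}$$

**Step 1: A first pencil, in cases (a) and (b).** Take $x$ as in (b), or any $x\in K\setminus\kappa$ in case (a). Put $a=\varphi^*x$, and $b_c=\varphi^*(x-c)$ for $c\in\kappa^\times$. Since $\kappa(x)$ has cohomological dimension one, $a\cup b_c=0$. Taking residues gives
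$$w(a)=0\ \text{ and }\ w(b_c)\ne0\quad\Longrightarrow\quad a|_w=0.\tag{6}$$
We claim that $a\in V_{E_0}$ for some pencil $E_0$. Fix a model $X$.

In case (b), $a\in H^1(U,\mathbb Q_\ell)$ for some dense open $U\subset X$. The $b_c$ are linearly independent, so together they ramify along infinitely many divisors of $X$. The claim follows from (6) and Lemma 8.

In case (a), the $b_c$ give uncountably many classes modulo $\ell$. Only countably many classes modulo $\ell$ are unramified outside a given countable set of divisors. So by (6), $a$ vanishes on uncountably many prime divisors of $X$.

Now $X$ and $a$ are defined over a countable algebraically closed subfield of $k$, and one of these divisors, $D$, is not. Enlarge the subfield by one transcendental at a time. We find algebraically closed fields $k_1\subset k_2\subset k$, of relative transcendence degree one, such that $X$ and $a$ are defined over $k_1$, while $D$ is defined over $k_2$ but not over $k_1$.

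Let $L\subset k_2$ be a one-dimensional function field over $k_1$ over which $D$ is defined. Since $D$ is not defined over $k_1$, it dominates $X_{k_1}$. Comparing dimensions, $L(D)$ is a finite extension of $k_1(X)$. The class $a$ dies over $k(D)$, hence over $k_2(D)$, so its restriction to $L(D)$ comes from $L$. Extending scalars from $k_1$ to $k$ in $L\subset L(D)\supset k_1(X)$ proves the claim.

**Step 2: Every nondegenerate element has a pencil.** In case (c) this follows from Proposition 13 and Theorem 15(A), applied to the finite extensions of $K$.

In cases (a) and (b), let $w$ be $E_0$-horizontal. Then $w(a)=0$ and $a|_w\ne0$, so $w(b_c)=0$ by (6). By Lemma 7, the span of the $b_c$ meets $V_{E_0}$ in an infinite-dimensional space. This space restricts injectively to each open subgroup of $D_w$.

So every open subgroup of $D_w$ has non-procyclic image in the free pro-$\ell$ group $G_{\kappa(x)}(\ell)$, and that image is nonabelian. Proposition 13 and Theorem 15(B) now apply to every finite extension of $K$.

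**Step 3: Two pencils occur.** Let $y\in\overline K^\times$ with $d(y)\ne0$. Such elements exist by (5). Again by (5), $y/c$ is nondegenerate for some $c\in\kappa^\times$. So if only one pencil $E$ occurs, then $d(\overline K^\times)\subset\mathcal D_E$. By (3), $E$ is then $G_F$-stable, so $F_0=E\cap F$ has dimension one.

Let $\sigma\in\ker(G_F\to G_{F_0})$. It acts trivially on $\mathcal D_E$. If $y'=\varphi(\sigma)y$ differed from $y$ for some $y\in\overline K$, then (3) would give
$$d\Big(\frac{y'-c}{y-c}\Big)=0\qquad\text{for all }c\in\kappa.$$
These elements of $K(y,y')$ generate a group of infinite rank modulo constants, which contradicts (5). So $\varphi(\sigma)=1$, and $\varphi$ factors through a curve. This is excluded by hypothesis.

**Step 4: The embedding.** By Corollary 20, $\varphi$ is induced by a place $\iota$, unique up to Frobenius twist. Suppose that $\iota(z)=0$ for some $z\ne0$. Multiplying by a nondegenerate element if necessary, we may assume that $z\notin\kappa$. Then (4) gives $d(1-\zeta z)=0$ for every root of unity $\zeta$, which contradicts (5). Hence $\iota$ is a field embedding. ∎
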